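\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Comparison for Trudinger's equation]{The sharp range of the comparison principle for Trudinger's equation with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-negative solutions of finite energy to Trudinger's doubly nonlinear equation with a bounded measurable coefficient. For $p\ge 4/3$ we prove comparison and uniqueness in every bounded open set, with no regularity or positivity assumption on the boundary values. The exponent is optimal: for each $1<p<4/3$ we construct an equation having two bounded solutions with the same initial and boundary values.
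\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Cauchy--Dirichlet problem for non-negative weak solutions of Trudinger's equation
\begin{equation}\label{eq}
\partial_t u^{p-1}={\rm div}\big(a(x,t)\,|Du|^{p-2}Du\big)\qquad\text{in }\Omega_T=\Omega\times\,]0,T[.
\end{equation}
Here $p>1$, $\Omega\subset\R^N$ is bounded and open, and $a$ is a measurable function such that
\begin{equation}\label{ell}
\Lambda^{-1}\le a(x,t)\le\Lambda
\end{equation}
for some $\Lambda\ge1$. Multiples of solutions are solutions, but for $p\neq2$ constants cannot be added to them. The level $u=0$ thus plays a special role, which affects the local and the global theory very differently.

\vskip4pt
{\em -- Local theory}\\
The equation goes back to \cite{T}, where it is shown to obey a Harnack inequality of the same form as the heat equation; see also \cite{KK}. Solutions are locally H\"older continuous, and we refer to \cite{BDL} for a proof and for the history. These results hold for every $p>1$ and require nothing beyond \eqref{ell}.

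\vskip4pt
{\em -- Comparison and uniqueness}\\
It is much less clear whether a solution is determined by its initial and boundary values, even if $a\equiv1$. The question is singled out by Lindgren and Lindqvist \cite{LL}. The formal argument, testing with the sign of $u-v$, needs integrable time derivatives, and under this assumption comparison is due to Alt and Luckhaus \cite{AL}. Otto \cite{O} removed the assumption when the operator and the boundary values do not depend on time.

For general boundary values, the published results we know of are of two kinds. The first kind restricts the zeros of the data. In \cite{LL} one of the two functions is bounded away from zero, in \cite{BS} this is asked only of the lateral values of the supersolution, and in \cite{BDGLS} one of the two solutions vanishes on the whole lateral boundary. The second kind allows changes of sign, but asks for regularity of the data. Anttila, Lindqvist and Parviainen \cite{ALP} treat sufficiently smooth boundary values, and Anttila and Parviainen \cite{AP} those which are H\"older continuous in time with a large enough exponent. None of these results covers an arbitrary non-negative solution of finite energy, whose boundary values may be rough and vanish on a complicated set.

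\vskip4pt
{\em -- The result}\\
We solve this problem for the class \eqref{eq}--\eqref{ell}. In contrast with the local theory, the answer depends on $p$. Solutions are always non-negative and of finite energy, see Definition \ref{def}.

\begin{theorem}\label{main}\
\begin{enumerate}
\item[(i)] Let $p\ge4/3$, and let $u$ be a subsolution and $v$ a supersolution of \eqref{eq}--\eqref{ell} such that
\begin{equation}\label{lat}
(u-v)_+\in L^p(0,T;W^{1,p}_0(\Omega))
\end{equation}
and $u(\cdot,0)\le v(\cdot,0)$. Then $u\le v$ a.e.\ in $\Omega_T$. In particular, the Cauchy--Dirichlet problem has at most one solution.
\item[(ii)] Let $1<p<4/3$ and $N\ge1$. There exist a smooth bounded domain $\Omega$, a time $T$, a coefficient $a$ satisfying \eqref{ell} for some $\Lambda$, and two bounded solutions $u\not\equiv v$ of \eqref{eq} such that
\[
u-v\in L^p(0,T;W^{1,p}_0(\Omega)),\qquad u(\cdot,0)=v(\cdot,0)=0.
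\]
\end{enumerate}
\end{theorem}

A few remarks are in order.
\begin{enumerate}
\item {\em The exponent $4/3$.}\\
Part (i) rests on the fact that, for $p\ge4/3$, the functions $u^p(u/v)^k$, $k>0$, are entropies for pairs of positive solutions: their dissipation has a sign. They have the homogeneity of the energy, which allows us to discard the flux through the boundary. Part (ii) rests on a discrete version of the solution $e^{t}x^{3/2}$, which corresponds to a coefficient proportional to $x^p$. The two computations are independent and give the same threshold.

\item {\em Assumptions on the operator.}\\
Besides growth, the proof of (i) uses only the homogeneity of the flux $A$ and the inequality $A(\xi)\cdot\eta\le (A(\xi)\cdot\xi)^{1/p'}(A(\eta)\cdot\eta)^{1/p}$. It therefore applies to $A=D_\xi F(x,t,\xi)$ whenever $F$ is convex, $C^1$ and positively $p$-homogeneous in $\xi$, and comparable to $|\xi|^p$. The orthotropic $p$-Laplacian is an example.

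\item {\em Methods.}\\
The use of convexity in place of a time derivative comes from \cite{AL}. Test functions depending on $u/v$ are classical for homogeneous elliptic problems, see \cite{DS}. In (ii), as in Tikhonov's example \cite{Ty}, the difference of the two solutions comes from infinitely far away. Here it crosses infinitely many boundary layers, each of which amplifies the signal received from the next thinner one.

\item {\em What is not proved.}\\
The coefficient in (ii) is discontinuous and $\Lambda$ is large. We do not decide the particular case $a\equiv1$, $p<4/3$, and we do not consider solutions which change sign.
\end{enumerate}

\vskip4pt
{\em -- Plan of the paper}\\
Section \ref{s2} contains a construction of cut-off functions and an elementary inequality. In section \ref{s3} we derive the entropy inequalities. Parts (i) and (ii) of the theorem are proved in sections \ref{s4} and \ref{s5}. The finite-dimensional example on which (ii) is built is given in the appendix.

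\section{Preliminaries}\label{s2}

We set
\[
q=\frac1{p-1},\qquad p'=q+1,\qquad \theta=\min\{q,1/q\},\qquad A(\xi)=a(x,t)|\xi|^{p-2}\xi.
\]
For values of solutions, capital letters denote $(p-1)$-th powers: $U=u^{p-1}$, $V=v^{p-1}$, $W=w^{p-1}$.

\begin{definition}\label{def}
A subsolution of \eqref{eq} is a non-negative function $u\in C([0,T];L^p(\Omega))\cap L^p(0,T;W^{1,p}(\Omega))$ such that $\partial_tU\le{\rm div}A(Du)$ in the sense of distributions. Supersolutions satisfy the opposite inequality, and solutions satisfy both.
\end{definition}

We need two standard local facts, see \cite{T,KK}. If $u$ is a subsolution and $v$ a supersolution, then
\begin{equation}\label{loc}
u\in L^\infty_{\rm loc}(\Omega_T),\qquad Dv^\gamma\in L^p_{\rm loc}(\Omega_T)\quad\text{for }0<\gamma<1/p'.
\end{equation}
The second one follows by testing with $(v+\eps)^{1-p+\gamma p}\zeta^p$ and letting $\eps\to0$.

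The next lemma replaces Hardy's inequality, which may fail in a general open set.

\begin{lemma}[Cut-off functions]\label{cut}
Let $w\in L^p(0,T;W^{1,p}_0(\Omega))$. There are compactly supported $\zeta_j\in W^{1,p}(\Omega)$, with $0\le\zeta_j\le1$, such that $\zeta_j\to1$ a.e.\ on $\{w\ne0\}$ and $wD\zeta_j\to0$ in $L^p(\Omega_T)$.
\end{lemma}

\begin{proof}
Let $z(x)=\|w(x,\cdot)\|_{L^p(0,T)}$. For smooth $w$ we have $|Dz(x)|\le\|Dw(x,\cdot)\|_{L^p(0,T)}$, so in general $z\in W_0^{1,p}(\Omega)$ by approximation. Take $0\le\varphi_j\in C^\infty_c(\Omega)$ converging to $z$ in $W^{1,p}$ and a.e., and put $\zeta_j=\min\{1,\varphi_j/(z+1/j)\}$. Then $\zeta_j\to1$ a.e.\ on $\{z>0\}$ and
\[
z|D\zeta_j|\le|D\varphi_j-Dz|+(1-\zeta_j)|Dz|.
\]
The right-hand side tends to zero in $L^p(\Omega)$, since $Dz=0$ a.e.\ on $\{z=0\}$.
\end{proof}

The restriction on $p$ enters only through the following inequality.

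\begin{lemma}\label{alg}
Let $p\ge4/3$. Writing $\alpha=y-1$ and $\beta=y^{p-1}-1$, define
\[
\Psi(\mu)=\sup_{y>1}\ q\,\frac{\mu(\alpha+\beta)-p'}{\alpha\beta},\qquad\mu>0.
\]
Then $\Psi$ is locally Lipschitz, $\Psi(\mu)\le C\mu^{1+\theta}$ for $\mu\le1$, and
\begin{equation}\label{Psi}
\mu^2/p\le\Psi(\mu)<\mu^2+\mu\qquad\text{for all }\mu>0.
\end{equation}
\end{lemma}

\begin{proof}
Choosing $y$ with $\alpha+\beta=2p'/\mu$ and using $4\alpha\beta\le(\alpha+\beta)^2$ gives the lower bound. The quotient tends to $-\infty$ as $y\to1$ and to $0$ as $y\to\infty$, so the supremum is attained. Being finite and convex, $\Psi$ is locally Lipschitz. If $\mu\le1$ and the quotient is positive, then $\max\{\alpha,\beta\}\ge1/(2\mu)$. Hence $\min\{\alpha,\beta\}\ge c\mu^{-\theta}$, and $\Psi(\mu)\le C\mu^{1+\theta}$ follows.

Put $P=\alpha/q$ and $Q=\beta/q$, so that $qQ=(1+qP)^{1/q}-1$. The upper bound in \eqref{Psi} amounts to
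\[
E:=\mu Q\big((\mu+1)P-1\big)+1-\mu P+\frac1q>0\qquad\text{for all }P>0.
\]
If $(\mu+1)P<1$, then $qQ\le e^P-1\le P/(1-P)$, whence $E\ge(1-\mu P)(1+1/q)>0$. If $(\mu+1)P\ge1$, keep $\mu$ and $P$ fixed. Then $Q$ is a decreasing function of $q$, and so is $E$. As $q\le3$, it suffices to consider $q=3$. In that case $\alpha=3\beta+3\beta^2+\beta^3$ and
\[
9E=(\mu^2+\mu)\alpha\beta-3\mu(\alpha+\beta)+12=3\Big(\mu\beta+\frac{\mu\beta^2}{2}-2\Big)^2+\Big(\mu+\frac{\mu^2}4\Big)\beta^4>0.\qedhere
\]
\end{proof}

\section{Entropy inequalities}\label{s3}

In this section $p>1$ is arbitrary, $u$ is a subsolution, $v$ is a supersolution and \eqref{lat} holds. For a function $H(U,V)$ with partial derivatives $H_U$, $H_V$, we define the dissipation
\[
\mathcal D=A(Du)\cdot D\big(H_U(U,V)\big)+A(Dv)\cdot D\big(H_V(U,V)\big).
\]

\begin{lemma}[Entropy inequality]\label{ent}
Suppose that $V\ge c\ge0$. Let $H$ be convex and $C^1$ on $[0,\infty[\,\times[c,\infty[$, vanish for $U\le V$, and satisfy
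\begin{equation}\label{HH}
0\le H_U\le C(u-v)_+,\qquad 0\le -H_V\le C(u-v)_+.
\end{equation}
Assume that $H_U(U,V)$ and $H_V(U,V)$ have spatial gradients in $L^p_{\rm loc}(\Omega_T)$, and that $\mathcal D\ge-G$ with $0\le G\in L^1(\Omega_T)$. Then, for all $t\in[0,T]$,
\[
\int_\Omega H(U,V)(x,t)\,dx\le\int_\Omega H(U,V)(x,0)\,dx+\iint_{\Omega_T}G\,dx\,dt.
\]
\end{lemma}

\begin{proof}
Since $0\le H\le Cu^p$, the function $H(t)=H(U,V)(\cdot,t)$ is continuous with values in $L^1(\Omega)$. By convexity,
\[
H(t)-H(t-\eps)\le H_U(t)\big(U(t)-U(t-\eps)\big)+H_V(t)\big(V(t)-V(t-\eps)\big).
\]
Let $\zeta_j$ be given by Lemma \ref{cut} for $w=(u-v)_+$. By \eqref{loc} and \eqref{HH}, $H_U$ and $H_V$ are locally bounded. Hence, for a.e.\ $t$, both $\zeta_jH_U(t)$ and $-\zeta_jH_V(t)$ are non-negative elements of $W^{1,p}_0(\Omega)$. We use them as time-independent test functions on $[t-\eps,t]$, for $u$ and $v$ respectively. Divide by $\eps$, integrate over $t\in[t_1,t_2]\subset\,]0,T[$ and let $\eps\to0$. The Steklov averages of the fluxes converge in $L^{p'}$, so
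\[
\int_\Omega H\zeta_j\,dx\Big|_{t_1}^{t_2}\le-\int_{t_1}^{t_2}\!\!\int_\Omega\mathcal D\,\zeta_j+C\iint_{\Omega_T}\big(|Du|^{p-1}+|Dv|^{p-1}\big)(u-v)_+|D\zeta_j|.
\]
The first term on the right is at most $\iint G$ and the second vanishes as $j\to\infty$. We conclude by continuity in time.
\end{proof}

We shall take
\[
H=U^rf(s),\qquad s=V/U,
\]
with $r\ge1$ and $f\ge0$ convex, non-increasing, $C^1$ and piecewise $C^2$ on $]0,\infty[$. Then
\begin{equation}\label{hess}
\begin{gathered}
U^2H_{UU}=U^r\big(s^2f''-2(r-1)sf'+r(r-1)f\big),\\
UVH_{UV}=U^r\big((r-1)sf'-s^2f''\big)\le0,\qquad V^2H_{VV}=U^rs^2f''.
\end{gathered}
\end{equation}
Where $u,v>0$, put $X=Du/u$, $Y=Dv/v$, $\xi=|X|$ and $\eta=|Y|$. The chain rule gives
\[
\mathcal D=(p-1)\,a\,\big[U^2H_{UU}\,\xi^p+UVH_{UV}(\xi^{p-2}X\cdot Y+\eta^{p-2}Y\cdot X)+V^2H_{VV}\,\eta^p\big].
\]
The jumps of $f''$ are immaterial, since $X=Y$ a.e.\ on each level set of $s$. By the Cauchy--Schwarz inequality,
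\begin{equation}\label{diss}
\begin{split}
\frac{\mathcal D}{(p-1)\,a\,U^r}\ge{}& s^2f''\,(\eta-\xi)(\eta^{p-1}-\xi^{p-1})\\
&+(r-1)sf'\,(\xi^{p-1}\eta+\xi\eta^{p-1}-2\xi^p)+r(r-1)f\,\xi^p.
\end{split}
\end{equation}

The choice $r=1$ gives the comparison principle of \cite{LL} for measurable coefficients. We need it in section \ref{s5}.

\begin{corollary}\label{L1}
If $\operatorname{ess\,inf}v>0$, then $t\mapsto\int_\Omega(U-V)_+\,dx$ is non-increasing.
\end{corollary}

\begin{proof}
Let $r=1$, and let $f$ be smooth, convex, affine near $0$ and zero on $[1,\infty[$. Then $H$ is convex. As $v$ is bounded away from zero, $H_U=f-sf'$ and $H_V=f'$ are Lipschitz functions of $(u,v)$, and they vanish for $u\le v$. By \eqref{diss}, Lemma \ref{ent} applies with $G=0$, starting from any time. It remains to let $f\to(1-s)_+$ uniformly.
\end{proof}

\section{Proof of the comparison principle}\label{s4}

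\begin{proof}[Proof of Theorem \ref{main} (i)]
Fix $0<s_0<s_1<1$, and let $k$ be so large that $j:=k(1-s_1)/s_1\ge p'+2$. We use the entropy $H=U^{p'}f(V/U)=u^pf(s)$, where $f$ is $s^{-k}$ modified near $s=0$ and $s=1$.

Let $\mu$ solve
\[
s\mu'=\mu^2+\mu-\Psi(\mu)\quad\text{for }s\le s_0,\qquad\mu(s_0)=k.
\]
By Lemma \ref{alg} the right-hand side is positive, and equals $\mu(1+O(\mu^\theta))$ as $\mu\to0$. So $\mu$ is defined and positive on $]0,s_0]$, tends to $0$ with $s$, and $\mu\le Cs^{1/2}$. Then $s(\log(\mu/s))'=O(s^{\theta/2})$, which improves the bound to $\mu\le Cs$. Define
\[
f(s)=\begin{cases}
s_0^{-k}\exp\int_s^{s_0}\mu(z)\,\frac{dz}{z}&\text{if }0\le s\le s_0,\\[2pt]
s^{-k}&\text{if }s_0\le s\le s_1,\\[2pt]
s_1^{-k}(1-s_1)^{-j}(1-s)_+^j&\text{if }s\ge s_1,
\end{cases}
\]
which is $C^1$ on $]0,\infty[$. Setting $\mu=k$ on $[s_0,s_1]$, we have
\begin{equation}\label{ff}
sf'=-\mu f,\qquad s^2f''=(\mu^2+\mu-s\mu')f\ge\Psi(\mu)f\qquad\text{on }]0,s_1[,
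\end{equation}
with equality for $s<s_0$. In particular $f$ and $f'$ are bounded and $0\le f''\le Cs^{\theta-1}$, so $f\in C^1([0,\infty[)$.

We check the hypotheses of Lemma \ref{ent}. By \eqref{hess}, the Hessian of $H$ is non-negative if $pff''\ge(f')^2$. On $]0,s_1[$ this follows from \eqref{ff} and \eqref{Psi}, and on $]s_1,1[$ from $j\ge p'$. Thus $H$ is convex.

Both $H_U=u\,(p'f-sf')$ and $H_V=uf'$ have the form $u\,\phi(s)$, with $|\phi|\le C(1-s)_+$ and $|s\phi'|\le Cs^\theta$. This gives \eqref{HH}. Take $0<\gamma<\min\{(p-1)\theta,1/p'\}$. As a function of $(u,v^\gamma)$, the product $u\,\phi(s)$ has partial derivatives bounded by $C$ and $Cu^{1-\gamma}$. By \eqref{loc}, the gradients of $H_U(U,V)$ and $H_V(U,V)$ belong to $L^p_{\rm loc}(\Omega_T)$.

It remains to bound $\mathcal D$ from below, almost everywhere.
\begin{itemize}
\item On $\{u\le v\}$ we have $\mathcal D=0$.
\item On $\{v=0<u\}$ we have $Dv=0$ and $\mathcal D=p'f(0)\,a\,|Du|^p\ge0$.
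\item On $\{0<s<s_1\}$, all the terms in \eqref{diss} are non-negative if $\eta\le\xi$ or $\xi=0$. Otherwise let $y=\eta/\xi>1$. By \eqref{ff} and the definition of $\Psi$, the right-hand side of \eqref{diss} is at least
\[
f\,\xi^p\big[\Psi(\mu)\alpha\beta-q\mu(\alpha+\beta)+qp'\big]\ge0.
\]
\item On $\{s_1\le s<1\}$ only the middle term in \eqref{diss} can be negative. Here $|f'|\le ks_1^{-k-1}$ and $u\le s_1^{-q}v$, so that $\mathcal D\ge-C_*ks_1^{-k}(|Du|^p+|Dv|^p)$ with $C_*=C_*(p,\Lambda,s_1)$.
\end{itemize}
Now $H$ vanishes at $t=0$, and $f\ge s_0^{-k}$ on $[0,s_0]$. Lemma \ref{ent} therefore yields
\[
\int_{\{V(\cdot,t)\le s_0U(\cdot,t)\}}u^p(x,t)\,dx\le C_*\,k\,\Big(\frac{s_0}{s_1}\Big)^k\iint_{\Omega_T}|Du|^p+|Dv|^p\,dx\,dt.
\]
Letting $k\to\infty$ shows that $V\ge s_0U$ a.e., and $s_0<1$ was arbitrary.
\end{proof}

\section{Non-uniqueness below the critical exponent}\label{s5}

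From now on $1<p<4/3$ and $\langle z\rangle=|z|^{p-2}z$. We work in one space dimension until the last lines of the proof.

Consider a chain of cells with masses $m_0,\dots,m_L>0$, $m_L=1$, and values $w_i(t)\ge0$. The cells are joined by conductances $k_1,\dots,k_L>0$ and fed by an input $g(t)\ge0$:
\begin{equation}\label{ode}
m_i\dot W_i=J_{i+1}-J_i,\qquad J_0=0,\quad J_i=k_i\langle w_i-w_{i-1}\rangle\ \ (1\le i\le L),\quad J_{L+1}=g^{p-1}-W_L.
\end{equation}
By the monotonicity of the fluxes, $\sum m_i(W_i-\widetilde W_i)_+$ is non-increasing for two solutions with inputs $g\le\tilde g$. This gives comparison and uniqueness, hence continuous dependence on data and parameters. The same holds for the variants of \eqref{ode} used below. The following statement is proved in the appendix.

\begin{proposition}\label{chain}
There exist a chain, an integer $K\ge1$, numbers $C_1,T_0,T_1>0$ and $1=\lambda_1<\lambda_2<\lambda_3$ with the following property. Let $\chi(t)=1$ for $t<0$ and $\chi(t)=-K$ for $t\ge0$, and put
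\[
g_\alpha(t)=C_1e^t\lambda_\alpha^{\chi(t)},\qquad t\in[-T_0,T_1],\quad\alpha=1,2,3.
\]
Let $F_\alpha=w_0(T_1)$, where $w$ solves \eqref{ode} with input $g_\alpha$ and $w(-T_0)=0$. Then
\begin{equation}\label{F}
F_1<1,\qquad F_2>1,\qquad F_3<1.
\end{equation}
Moreover, $g_3\le1/2$ and $\int_{-T_0}^{T_1}g_3^p\,dt<m_0/2$.
\end{proposition}

We shall feed each chain by repeated runs of a smaller copy of it. The three inequalities in \eqref{F} will give, in this order, an upper bound for $v$, a lower bound for $u$, and a bound for the energy of both.

\vskip4pt
{\em -- Feeding in portions}\\
For an integer $R$ let $\Delta=(T_0+T_1)/R$, $\rho=\Delta/m_0$ and $t_l=-T_0+(l-1)\Delta$. Starting from $w=0$, perform the following two operations for $l=1,\dots,R$.
\begin{itemize}
\item[(a)] Switch off all the conductances. Join cell $L$ to an extra cell, of mass $\rho m_0$ and initial value $g_\alpha(t_l)$, through a conductance $\rho^{1-p}$ for a time $\rho^pS$.
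\item[(b)] Remove the extra cell, and run \eqref{ode} with $J_{L+1}=0$ for a time $\Delta$.
\end{itemize}
In the limit $S\to\infty$, operation (a) adds $\frac{\Delta}{1+\Delta}(g_\alpha(t_l)^{p-1}-W_L)$ to $W_L$. This is a splitting scheme for \eqref{ode}. It converges as $R\to\infty$, by the Arzel\`a--Ascoli theorem and uniqueness. We can therefore fix $R$, and then $S$, so that the final values of $w_0$ satisfy \eqref{F}, and
\begin{equation}\label{rho}
R\rho^p<1,\qquad\rho\sum_{l=1}^Rg_3(t_l)^p\le\frac12.
\end{equation}

\vskip4pt
{\em -- The coefficient}\\
Fix an integer $n_0$ with $\lambda_2^{n_0(p-1)}>2\cdot4^{p-1}$. We define a tree, whose nodes $\sigma$ are words in the letters $1,\dots,R$, of length $|\sigma|$. Each node has a counter $n(\sigma)$ and three levels $\ell_\alpha(\sigma)$:
\[
n(\emptyset)=n_0,\quad n(\sigma l)=n(\sigma)+\chi(t_l),\qquad\ell_\alpha(\emptyset)=\lambda_\alpha^{n_0},\quad\ell_\alpha(\sigma l)=g_\alpha(t_l)\,\ell_\alpha(\sigma).
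\]
A node with $n(\sigma)\le0$ is a {\em leaf}. The other nodes are {\em inner} and have the children $\sigma1,\dots,\sigma R$. Note that $n>-K$ and $\ell_\alpha=\lambda_\alpha^n\ell_1$. Together with \eqref{rho} and $g_3\le1/2$, this gives
\begin{equation}\label{lev}
\max\{\ell_1,\ell_2\}\le\lambda_3^K\ell_3,\qquad\ell_3(\sigma)\le\lambda_3^{n_0}2^{-|\sigma|},\qquad\sum_\sigma\rho^{|\sigma|}\ell_3(\sigma)^p<\infty.
\end{equation}
To work {\em in the units of $\sigma$}, for a given $\alpha$, means to divide lengths by $\rho^{|\sigma|}$, times by $\rho^{p|\sigma|}$ and values by $\ell_\alpha(\sigma)$. This preserves \eqref{eq} and the values of $a$.

By \eqref{rho} there is $\tau>0$ with $\tau=(R+1)\Delta+R\rho^p\tau+1+S$. Each node is alive during an interval of length $\tau$ in its own units, the root during $[0,\tau]$. The last part of its life, of length $S$, is its {\em delivery}. The life of an inner node consists of the consecutive intervals
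\[
\text{gap, life of }\sigma1,\ \text{gap, life of }\sigma2,\ \dots,\ \text{life of }\sigma R,\ \text{gap, rest, delivery},
\]
where the {\em gaps} have length $\Delta$ and the {\em rest} has length $1$. Since $R\rho^p<1$, for a.e.\ $t$ there is a deepest living node. We call $j(t)$ its length.

Let $\delta,k_*\in\,]0,1[$ be small numbers, to be chosen. {\em Block} $j\ge0$ is an interval made up, from left to right, of
\[
\text{cell }L,\ \text{valve }L,\ \text{cell }L-1,\ \text{valve }L-1,\ \dots,\ \text{cell }0,\ \text{valve }0.
\]
Cell $i$ has length $\rho^jm_i$ and each valve has length $\rho^j\delta$. Block $j+1$ lies immediately to the left of block $j$, and the blocks fill $\Omega=\,]0,x_0[$. During its life, a node $\sigma$ owns block $|\sigma|$. The {\em reservoir} at time $t$ is the part of $\Omega$ to the left of valve $0$ of block $j(t)+1$. The cells and valves inside it are regarded as merged into it. We set
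\[
a=\delta^{1-p}\quad\text{in the cells and in the reservoir},\qquad a=k\,\delta^{p-1}\quad\text{in the valves}.
\]
Here $k=k_i$ in valve $i\ge1$ during the gaps of its owner, and $k=1$ in valve $0$ during the delivery of its owner. In all other cases $k=k_*$, and the valve is called {\em closed}. Since $a$ takes finitely many positive values, \eqref{ell} holds.

For $d\ge1$ we also consider the truncated tree, in which all the nodes of length $d$ are declared leaves, and the corresponding coefficient $a_d$. The next two lemmas concern this tree. No constant will depend on $d$ or on the node.

\vskip4pt
{\em -- Barriers}\\
Fix $\alpha$ and an inner node, and use its units. Give its cells the value $\eps>0$ at its birth. Let cell $0$ of its $l$-th child take part during the delivery of that child, starting from the value $g_\alpha(t_l)$. Each of these cells evolves by
\begin{equation}\label{model}
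m\dot W=J_{\rm in}-J_{\rm out}\pm\eta,
\end{equation}
with the sign $+$ for $\alpha=1,3$ and $-$ for $\alpha=2$. Here $m$ is the length of the cell, and $J_{\rm in}$, $J_{\rm out}$ are the {\em discrete fluxes} through the valves on its left and right. The discrete flux is $k_i\langle w_{\rm left}-w_{\rm right}\rangle$ in the open valve $i\ge1$, it is $\rho^{1-p}\langle w_{\rm left}-w_{\rm right}\rangle$ in the open valve $0$ of a child, and it is zero in closed valves.

For $\eps=\eta=0$, this is the procedure (a)--(b). Hence there is $b\in\,]0,1[$ such that, for small $\eps$ and then small $\eta$, all values stay positive and throughout the rest
\begin{equation}\label{rest}
w_0<1\quad\text{if }\alpha=1,3,\qquad w_0>1+2b\quad\text{if }\alpha=2.
\end{equation}
Let $\beta_0=m_0\big((1+2b)^{p-1}-(1+b)^{p-1}\big)$. We take $\eps$, and a further number $\vartheta\in\,]0,m_0/2]$, so small that
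\begin{equation}\label{small}
\eps^{p-1}\sum_im_i+\vartheta\rho\sum_lg_2(t_l)^{p-1}\le\beta_0/2.
\end{equation}

For $\alpha=1,3$ we complete these values as follows.
\begin{itemize}
\item The cells of a leaf start from $1/2$, in its units, and obey $m\dot W=\eta$. For small $\eta$ they stay below $1$.
\item When a node starts its delivery, its cell $0$ jumps up to $1$, which is $g_\alpha(t_l)$ in the units of the parent. It then follows the system of the parent, while the other cells obey $m\dot W=\eta$.
\item On each maximal time interval in which $\sigma$ is the deepest living node, the value of the reservoir decreases affinely from $M\ell_\alpha(\sigma)$. It ends at half the initial value of the child about to be born, or at $\ell_\alpha(\sigma)$ if there is none.
\item The end point $x_0$ has the value $\ell_\alpha(\emptyset)$. We stop at $T=\tau-S$, before the delivery of the root.
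\end{itemize}
The values of the cells and the final values of the reservoir do not involve $M$. So we can fix $M$ such that, whenever the reservoir changes, its new value is at least twice all the previous values in the same region. After a change of units, only finitely many functions of time occur in this description. They are all positive and piecewise Lipschitz, and none depends on $k_*$ or $\delta$.

For $\alpha=2$ we consider one inner node at a time, up to the start of its delivery. We give the value $0$ to the reservoir, to $x_0$, and to all the cells not taking part in \eqref{model}.

\begin{lemma}\label{lift}
If $k_*$ and then $\delta$ are small enough, the following holds for the coefficient $a_d$.
\begin{enumerate}
\item For $\alpha=1,3$ there is a function $\overline w_\alpha$ on $\Omega_T$ with positive infimum, which is a supersolution between finitely many times, at which it jumps upwards. In local units it exceeds the values just defined by at most $C\delta$ on the cells and the reservoir, and it is bounded by $C$ on the valves. At $x=0$ it equals the value of the reservoir.
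\item For $\alpha=2$ and each inner node there is a function $\underline w\ge0$, vanishing on $\partial\Omega$, which is a subsolution between finitely many times. In the units of the node it lies below the values just defined by at most $C\delta$ on the cells, and it is bounded by $C$. It jumps downwards, except on cell $0$ of a child and the two adjacent valves when that child starts its delivery.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in local units and write $\mathcal J=-a_d\langle\overline w_x\rangle$. We need $\partial_t\overline W+\partial_x\mathcal J\ge0$ inside each piece, and non-negative jumps of $\mathcal J$, from left to right, at the interfaces.

For a cell, split time into finitely many intervals on which $J_{\rm in}$ and $J_{\rm out}$ differ by at most $\eta/10$ from constants $P$ and $Q$. On each interval put
\[
\overline w=w(t)+\delta\big(\omega(x)+\varsigma(t)\big).
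\]
Here $\min\omega=0$, and $-\langle\omega'\rangle$ is affine, equal to $P+\eta/5$ at the left end of the cell and to $Q-\eta/5$ at the right end. The function $\varsigma$ decreases affinely to $0$ from a constant larger than all the functions $\omega$, so that the jumps in time are upwards. Then $\mathcal J=-\langle\omega'\rangle$, and by \eqref{model}
\[
m\big(\partial_t\overline W+\partial_x\mathcal J\big)\ge\eta-\frac{\eta}5-\frac{2\eta}5-C\delta>0.
\]
In the reservoir $[0,m]$ put $\overline w=w(t)+\delta\omega(x)$, with $\omega(0)=0$ and $\langle\omega'\rangle=B(1+m-x)$. For a large constant $B$ this is a supersolution, and $\mathcal J=-B\le-\eta$ at the right end.

In a valve, let $y\in[0,1]$ be the normalized coordinate, and let $z_0(t)$, $z_1(t)$ be the values of $\overline w$ already assigned at its ends. Put
\[
\overline w=(1-y)z_0+yz_1+\eps_1(z_0+z_1)\,y(1-y).
\]
This is increasing in $z_0$ and $z_1$, so it jumps upwards with them. If $k_*$, $\eps_1$ and $\delta$ are small, $\mathcal J$ differs from the discrete flux by at most $\eta/10$, in the units of either neighbour. Hence $\mathcal J$ has non-negative jumps at the interfaces. Since $p<2$, we have $\partial_x\mathcal J\ge c\,k_*\eps_1/\delta$ in the valve, while $\partial_t\overline W$ is bounded independently of $\delta$. So $\overline w$ is a supersolution there for small $\delta$. When the reservoir changes, the factor $2$ in the definition of the values makes the jump upwards. This proves (1).

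For (2), reverse the signs of $\pm\eta/5$, $\varsigma$ and $\eps_1$, normalize by $\max\omega=0$, and put $\underline w=0$ where the value is $0$. In a valve with one end value equal to zero, $\underline W$ is the $(p-1)$-th power of the other end value times a fixed function of $y$, so $\partial_t\underline W$ is still bounded. At that end the jump of the flux has the right sign because $\underline w\ge0$.
\end{proof}

\vskip4pt
{\em -- The two solutions}\\
We define two solutions $u_d$, $v_d$ of \eqref{eq} with coefficient $a_d$. During the gap which precedes the life of a leaf $\sigma$ we prescribe
\begin{equation}\label{data}
v_d(0,t)=\ell_1(\sigma),\qquad u_d(0,t)=\max\{\ell_1(\sigma),\ell_2(\sigma)\}.
\end{equation}
On the rest of the parabolic boundary both equal a constant $\eps_d\in\,]0,1/d[$, smaller than the values \eqref{data} and than $\inf\overline w_1$, $\inf\overline w_3$. The coefficient and the data are piecewise constant in time. So the solutions exist by \cite{AL}, applied on finitely many consecutive intervals, and they are at least $\eps_d$.

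In the gap preceding a leaf $\sigma$ we have $\overline w_\alpha(0,t)\ge\ell_\alpha(\sigma)/4$. Corollary \ref{L1} and \eqref{lev} thus give
\begin{equation}\label{up}
v_d\le4\,\overline w_1,\qquad v_d\le u_d\le4\lambda_3^K\,\overline w_3.
\end{equation}

\begin{lemma}\label{low}
Let $k_*$ and then $\delta$ be small enough. For every node, in its units with $\alpha=2$,
\begin{equation}\label{def0}
\int_{\text{\rm cell }0}(1-U_d)_+\,dx\le\vartheta\qquad\text{at the start of its delivery.}
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be a cell, or the reservoir, during a time interval $I$ of bounded length in which the adjacent valves are closed. Let $c\in[1,2]$, and in the case of the reservoir assume $u_d(0,t)\ge c$ on $I$. Let $\zeta$ be equal to $1$ on $E$ and decrease affinely to $0$ across the adjacent valves, so that $\int a_d|\zeta'|^p\,dx\le Ck_*$. Testing with $(c-u_d)_+\zeta^p$ gives $\iint a_d|\partial_x(c-u_d)_+|^p\zeta^p\le C$, and in particular
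\begin{equation}\label{osc}
\int_I\int_E|\partial_x(c-u_d)_+|^p\,dx\,dt\le C\delta^{p-1}.
\end{equation}
Next test with $\min\{1,(c-u_d)_+/h\}\zeta^p$, let $h\to0$ and use H\"older's inequality. For $t'<t''$ in $I$ we find
\begin{equation}\label{leak}
\int_E(c^{p-1}-U_d)_+\,dx\Big|_{t'}^{t''}\le C\big(\delta+k_*^{1/p}\big).
\end{equation}
The constants do not depend on $k_*$ or $\delta$.

We argue by induction from the leaves to the root. For a leaf, $u_d(0,t)\ge1$ during the preceding gap. By \eqref{osc}, at some time in that gap $(1-u_d)_+\le C\delta^{1/p'}$ on the whole reservoir, which contains cell $0$ of the leaf. Apply \eqref{leak} to the reservoir until the birth of the leaf, and then to its cell $0$ until its delivery. This proves \eqref{def0}.

Now take an inner node whose children satisfy \eqref{def0}, and let $\underline w$ be given by Lemma \ref{lift}. At its birth, $\int(\underline W-U_d)_+\,dx\le\eps^{p-1}\sum m_i+C\delta$. By Corollary \ref{L1}, this integral can increase only when a child starts its delivery. For the $l$-th child the increase is at most $\vartheta\rho\,g_2(t_l)^{p-1}+C\delta$. By \eqref{small}, the integral stays below $\beta_0$.

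During the rest, $\underline w\ge1+2b$ on cell $0$ by \eqref{rest}. By the definition of $\beta_0$, the function $(1+b-u_d)_+$ then has a zero in cell $0$ at almost every time. So \eqref{osc} provides a time in the rest at which $u_d\ge1$ on the whole cell. From that time on we use \eqref{leak} with $c=1$, and \eqref{def0} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Fix $k_*$ and $\delta$ as in the two lemmas, and let $w$ be $u_d$ or $v_d$. By \eqref{up} and \eqref{lev}, $w$ is bounded independently of $d$. We first bound its energy.

Let $\sigma$ be a node and $j=|\sigma|$. During its life, \eqref{up} gives $w\le C\ell_3(\sigma)$ on a neighbourhood of block $j$ of size $c\rho^j$. We test with $(w-\eps_d)\zeta^p$, where $\zeta(x)$ is a cut-off function equal to $1$ on the block. It follows that the integral of $|w_x|^p$ over block $j$ and the life of $\sigma$ is at most $C\rho^j\ell_3(\sigma)^p$.

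There are at most $R+1$ time intervals in which $\sigma$ is the deepest living node. In each of them $w(0,t)$ is a constant $g$, and $w\le C\ell_3(\sigma)$ also to the left of block $j$. Testing with $(w-g)\zeta^p$ gives the same bound for the energy in that region. These sets cover $\Omega_T$, so by \eqref{lev}
\[
\iint_{\Omega_T}|w_x|^p\,dx\,dt\le C\sum_\sigma\rho^{|\sigma|}\ell_3(\sigma)^p\le C.
\]

On any compact subset of $\Omega$ we have $a_d=a$ for large $d$. Extend $u_d$ and $v_d$ by $\eps_d$ for $t<0$. By the interior H\"older estimate for bounded solutions \cite[Theorem 1.1]{BDL}, a subsequence converges locally uniformly in $\Omega\times[0,T]$, and weakly in $L^p(0,T;W^{1,p}(\Omega))$. The limits $u$, $v$ are bounded, belong to $C([0,T];L^p(\Omega))$ and vanish at $t=0$. They solve \eqref{eq} by Minty's monotonicity argument, applied to the local energy identity as in \cite{AL}.

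If $n(\sigma)\le0$, then $\ell_2(\sigma)\le\ell_1(\sigma)$. So the data \eqref{data} differ only for leaves of length $d$, and then by at most $C2^{-d}$, in view of \eqref{lev}. Hence $u-v\in L^p(0,T;W^{1,p}_0(\Omega))$.

On the other hand, let $E$ be cell $0$ of block $0$. By \eqref{rest} and \eqref{up}, $v(\cdot,T)\le4$ on $E$. Lemma \ref{low} for the root and the choice of $n_0$ give
\[
\int_EU(x,T)\,dx\ge\frac{m_0}2\lambda_2^{n_0(p-1)}>4^{p-1}m_0\ge\int_EV(x,T)\,dx.
\]
Thus $u\not\equiv v$, which settles the case $N=1$.

For $N\ge2$, take the annulus $\{y\in\R^N:1<|y|^N<1+x_0\}$ and put $x=|y|^N-1$. Then $u(x,t)$ and $v(x,t)$, as functions of $(y,t)$, solve \eqref{eq} with the coefficient $(N|y|^{N-1})^{-p}a(x,t)$.
\end{proof}

\appendix
\section{A finite-dimensional example}

Here we prove Proposition \ref{chain}. Let $\kappa=3/2$ and $\gamma=1+(p-1)\kappa$, so that $\kappa+\gamma=1+p\kappa$. The assumption $p<4/3$ is used through
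\[
(p-1)(\kappa+\gamma)^2-p\kappa\gamma=\tfrac14(3p-4)(3p^2+2p+1)<0.
\]
It allows us to choose $c$, and then an integer $K$, such that
\[
\frac{(p-1)(\kappa+\gamma)}{\kappa\gamma}<c,\qquad\mu:=p-(\kappa+\gamma)c>0,\qquad K>\frac{2p}\mu.
\]
For $h>0$ put
\[
b_0=\frac{p-1}{1-e^{-\kappa h}},\qquad b_+=\frac{b_0}{1-e^{-\gamma h}},\qquad b_-=e^{-(\kappa+\gamma)h}b_+.
\]
Then $b_+-b_->b_0$, and $h(b_+-b_-)\to(p-1)(\kappa+\gamma)/(\kappa\gamma)$ as $h\to0$. We fix $h$ with $h(b_+-b_-)<c$. For a small $\nu>0$ we then have
\begin{equation}\label{om}
b_0(e^\nu-1)\le\omega:=b_+(e^\nu-1)+b_-(e^{-\nu}-1)<c\nu/h.
\end{equation}

For a large integer $L$ let $T_1=hL/c$, and define the chain by
\[
m_0=\frac{e^{-hL}}{1-e^{-\gamma h}},\qquad m_i=e^{h(i-L)},\qquad k_i=\frac{(p-1)\,e^{h(i-1-L)}}{(1-e^{-\gamma h})(e^{\kappa h}-1)^{p-1}}\qquad(1\le i\le L).
\]
Substitution shows that $w_i^*=e^{t+\kappa h(i-L)}$ solves \eqref{ode} with the input $C_0e^t$, where $C_0^{p-1}=1+(p-1)/(1-e^{-\gamma h})$. Its output $\Theta_0=w_0^*(T_1)=e^{(1-\kappa c)T_1}$ satisfies
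\[
\Theta_0^p\ge e^{\mu T_1},\qquad m_0\Theta_0^p\ge e^{\mu T_1}.
\]

Let $G_\lambda(t)=C_0e^t\lambda^{\chi(t)}$ for $t\le T_1$, and let $\lambda_3=e^{T_1/K}$. Then $G_{\lambda_3}\le C_0\lambda_3$ and $\int G_{\lambda_3}^p\,dt\le2C_0^p\lambda_3^p$, while $\lambda_3^p\le e^{\mu T_1/2}$. So for large $L$
\begin{equation}\label{G3}
G_{\lambda_3}\le\frac{\Theta_0}2,\qquad\int_{-\infty}^{T_1}G_{\lambda_3}^p\,dt<\frac{m_0\Theta_0^p}2.
\end{equation}

Let $w^\lambda$ be the solution with input $G_\lambda$ which equals $\lambda w^*$ for $t\le0$. The values $w_i^*$ are positive and distinct, so the system is smooth near $w^*$, and we can define $\varphi_i=\partial_\lambda\log w_i^\lambda|_{\lambda=1}$. Linearizing \eqref{ode}, we find $\varphi_i(0)=1$ and, for $t>0$,
\begin{align*}
\dot\varphi_0&=b_0(\varphi_1-\varphi_0),\\
\dot\varphi_i&=b_+(\varphi_{i+1}-\varphi_i)+b_-(\varphi_{i-1}-\varphi_i)\qquad(0<i<L),\\
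\dot\varphi_L&=C_0^{p-1}(-K-\varphi_L)+b_-(\varphi_{L-1}-\varphi_L).
\end{align*}
By the maximum principle, $\varphi_i\ge-K$. By \eqref{om}, $\psi_i=e^{\nu(i-L)+\omega t}$ is a supersolution of the equations with $i<L$, and $\psi_L\ge1$. Hence $\varphi_i\ge1-(K+1)\psi_i$, and for large $L$
\[
\varphi_0(T_1)\ge1-(K+1)e^{-(\nu-h\omega/c)L}>0.
\]
We fix such an $L$. There are then $\lambda_2\in\,]1,\lambda_3[$ and $\Theta$ such that
\[
w_0^{1}(T_1)=\Theta_0<\Theta<w_0^{\lambda_2}(T_1).
\]
Since $w^\lambda(t)\to0$ as $t\to-\infty$, the contraction property of \eqref{ode} shows that both strict inequalities persist for the solutions starting from $0$ at time $-T_0$, if $T_0$ is large.

Finally set $C_1=C_0/\Theta$. By homogeneity $F_1<1<F_2$. The two bounds on $g_3$ follow from \eqref{G3}, and comparison with a constant gives $F_3\le1/2$. \qed

\end{document}
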